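\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,booktabs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\FF}{\mathbb{F}}
\renewcommand{\O}{\mathscr{O}}
\newcommand{\shL}{\mathscr{L}}
\newcommand{\maxid}{\mathfrak{m}}
\newcommand{\primid}{\mathfrak{p}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}

\title[The base point free theorem in characteristic seven]{Failure of the base point free theorem for terminal threefolds in characteristic seven}
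\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the base point free theorem, in the form in which it holds over the complex numbers, fails for $\QQ$-factorial terminal threefolds in characteristic seven. So do the descent of invertible sheaves along extremal contractions, and the vanishing of $H^1(X,\O_X)$ for terminal Fano threefolds. This happens in the range $p>5$, where the three-dimensional minimal model program is established. The examples are inseparable quotients of weighted hypersurfaces by Hamiltonian vector fields, and they also exist in characteristic two, three and five.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

For threefolds over an algebraically closed field $k$ of characteristic $p>0$, the prime five usually separates pathological from classical behavior. For $p>5$, flips, minimal models and Mori fiber spaces exist, by the work of Hacon and Xu \cite{HX}, Birkar \cite{Bir}, and Birkar and Waldron \cite{BW}. In the same range, three-dimensional klt singularities are Cohen--Macaulay, and here the bound is sharp \cite{ABL}. The goal of this paper is to show that one of the basic theorems of Mori theory does not respect this bound.

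Let $(X,\Delta)$ be a projective klt pair, and $L$ be a nef Cartier divisor such that $L-(K_X+\Delta)$ is nef and big. In characteristic zero, the \emph{base point free theorem} of Kawamata and Shokurov (\cite[Theorem 3.3]{KM}) asserts:
\begin{equation}
\tag{$*$}
\text{The linear system $|mL|$ is base point free for all integers $m\gg0$.}
\end{equation}
It matters that this holds for all large $m$, rather than for sufficiently divisible ones. Comparing two consecutive multiples, one sees that $L$ itself descends along the morphism that it defines. This yields the descent statement in the \emph{contraction theorem}: an invertible sheaf of degree zero on a $K_X$-negative extremal ray is a pullback under the contraction of that ray (\cite[Theorem 3.7]{KM}).

For threefolds in characteristic $p>5$, some multiple of $L$ is base point free \cite{BW}, and one would like to know whether $(*)$ holds. Tanaka \cite{Tan1} showed that descent fails for certain klt Mori fiber spaces in characteristic two and three. On the other hand, Bernasconi \cite{Ber1} proved $(*)$ for threefolds in large characteristic, provided that $L$ is not numerically trivial. His restriction on $p$ comes from the vanishing theorem for log del Pezzo surfaces, which Arvidsson, Bernasconi and Lacini \cite{ABL} later established for all $p>5$. What remains is the case $L\equiv 0$, that is, the following problem: \emph{is the Picard group of a log Fano threefold in characteristic $p>5$ torsion-free?}

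A companion problem is the vanishing of $H^i(X,\O_X)$ for $i>0$ on such threefolds. It holds for smooth Fano threefolds in all characteristics, by Shepherd-Barron \cite{SB} and Kawakami and Tanaka \cite{KT}. For log Fano threefolds with $p>5$, Gongyo, Nakamura and Tanaka \cite{GNT} proved the analogue for Witt vector cohomology modulo torsion. For large characteristics we refer to the recent work of Jiang \cite{Jia}. In the negative direction, Cascini and Tanaka \cite{CT} and Bernasconi \cite{Ber2} found klt Fano threefolds with $h^2(\O_X)\neq0$ for $p=2$ and $p=3$, respectively. Very recently, Waldron and Witaszek \cite{WW} constructed a smooth Fano fourfold with $h^1(\O_X)\neq 0$ in characteristic two.

Our main result is that both problems have a negative answer, already for terminal singularities and without boundary:

\begin{maintheorem}
{\rm (see Thm.\ \ref{main})}
Suppose $p\in\{2,3,5,7\}$. Then there are $\QQ$-factorial terminal Fano threefolds $X$ and $X'$ of Picard number one such that $\Pic(X)$ contains an element of order $p$, and $H^1(X',\O_{X'})\neq0$.
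\end{maintheorem}

In particular, $(*)$ and the contraction theorem fail for terminal threefolds in characteristic seven. These threefolds are also numerically impossible in characteristic zero, where the indices $r$ of the singular points satisfy Kawamata's inequality $\sum(r-1/r)<24$ from \cite{Kaw}:

\begin{maintheorem}
{\rm (see Thm.\ \ref{basket})}
For $p=7$, the above threefolds have degree $(-K)^3=1/105$ and six singular points, of indices $2,2,3,5,7,7$. Thus $\sum(r-1/r)=24+19/105$.
\end{maintheorem}

The example in characteristic seven is easy to write down. Give the variables $t,x_1,\ldots,x_4$ the weights $1,2,3,4,5$, and consider the hypersurface $Y\subset\PP(1,2,3,4,5)$ defined by
$$
2x_2x_4+6x_3^2+4x_1x_2^2+5x_1^4+\lambda t^6x_1=t^8,
$$
with $\lambda\in\{0,1\}$. Its homogeneous coordinate ring carries the derivation
$$
D=x_2\frac{\partial}{\partial x_1}+x_3\frac{\partial}{\partial x_2}+x_4\frac{\partial}{\partial x_3}+(3x_1x_3+5x_2^2+4x_1^3+3\lambda t^6)\frac{\partial}{\partial x_4},
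$$
which is the reduction modulo seven of a stationary equation from the Korteweg--de Vries hierarchy. It has degree one, has no zeros on the punctured cone, and satisfies $D^7=\lambda t^6D$. Our threefolds are the homogeneous spectra of the rings of invariants, with $\lambda=1$ for $X$ and $\lambda=0$ for $X'$. Roughly speaking, $Y$ has Fano index seven and passing to the quotient costs $p-1=6$, so the result is still Fano. The Hamiltonian nature of $D$ forces the singularities to be terminal, and the torsion sheaf consists of the local solutions of $Df=tf$.

Quotients by vector fields go back to Rudakov and Shafarevich \cite{RS}. Maddock \cite{Mad} and Tanaka \cite{Tan2} used them to obtain irregular del Pezzo surfaces over imperfect fields. We owe to Waldron and Witaszek \cite{WW} the idea that a linear form killed by a derivation of degree one yields a class in $H^1(\O)$ on the quotient. For $p=2$ and $\lambda=0$, we also use their derivation and cubic form, in four variables instead of six.

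\medskip
The paper has five sections. Section \ref{derivations} introduces the class of derivations that we use, and studies their rings of invariants. In Section \ref{singularities} we show that these rings define terminal Fano threefolds. Section \ref{torsion} deals with their Picard groups and cohomology. In Section \ref{hamiltonian} we exhibit suitable derivations for $p\leq7$. The consequences for Mori theory are drawn in Section \ref{consequences}.

\section{Homogeneous derivations}
\label{derivations}

Let $k$ be an algebraically closed field of characteristic $p>0$. Consider the polynomial ring $P=k[t,x_1,\ldots,x_4]$, graded by $\deg(t)=1$ and $\deg(x_i)=w_i\geq1$. Fix a scalar $\lambda\in k$, and set
$$
a=\lambda t^{p-1}.
$$
Let $D\colon P\to P$ be a $k[t]$-linear derivation that raises degrees by one, and $F\in P$ be a homogeneous polynomial. We call the pair $(D,F)$ \emph{admissible with parameter $\lambda$} if the following holds:
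\begin{enumerate}
\item[(A1)] We have $w_1+\ldots+w_4=2p$ and $\deg(F)=p+1$.
\item[(A2)] We have $D(F)=0$, and the divergence $\sum\partial(Dx_i)/\partial x_i$ vanishes.
\item[(A3)] We have $D^p=aD$.
\item[(A4)] Each of the ideals $(F,Dx_1,\ldots,Dx_4)$ and $(F,\partial F/\partial x_1,\ldots,\partial F/\partial x_4)$ has the origin as its only zero.
\end{enumerate}
Until the end of Section \ref{torsion} we fix such a pair, and write
$$
R=P/(F)\quad\text{and}\quad A=\Ker(D\colon R\to R).
$$
By (A4), the graded rings $R$ and $R/tR$ are hypersurfaces of dimension four and three that are smooth outside the vertex. Hence they are normal domains. The graded subring $A$ contains $t$ and all $p$-th powers. So it is a finitely generated normal domain, and $\Spec(R)\to\Spec(A)$ is a finite homeomorphism. Removing the vertices, we get a morphism
$$
\pi\colon U\lra V.
$$
Let $U_0\subset U$ and $V_0\subset V$ be the closed subschemes given by $t=0$. The schemes $U$ and $U_0$ are smooth and irreducible, and $D$ is a vector field without zeros on both. The $A$-linear operator
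$$
N=D^{p-1}-a
$$
has degree $p-1$ and satisfies $DN=ND=0$, by (A3).

\begin{proposition}
\label{exact sequence}
The morphism $\pi$ is flat of degree $p$, and the schemes $V$ and $V_0$ are smooth. The sequence
$$
0\lra\O_V\lra\pi_*\O_U\stackrel{D}{\lra}\pi_*\O_U\stackrel{N}{\lra}\O_V\lra0
$$
is exact, and stays exact after restriction to $V_0$.
\end{proposition}

\begin{proof}
Let $u\in U$ be a closed point, and set $C=\O_{U,u}$ and $B=\O_{V,\pi(u)}$. Then $B$ is the kernel of $D$ on $C$. Choose $z\in\maxid_C$ such that $Dz$ is a unit, and put $\partial=(Dz)^{-1}D$. By (A3) and Hochschild's formula (\cite[Theorem 25.5]{Mat}), the derivation $\partial^p$ is a multiple of $\partial$. Since $\partial z=1$, we get $\partial^p=0$. Taylor expansion now shows that $1,z,\ldots,z^{p-1}$ is a basis of $C$ over $B$ (\cite[Theorem 27.3]{Mat}). Thus $\pi$ is flat of degree $p$. Regularity descends along faithfully flat morphisms, so $V$ and $V_0$ are smooth.

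We have $N(z^{p-1})\equiv(p-1)!\,(Dz)^{p-1}$ modulo $z$, which is a unit. Hence $N\colon C\to B$ is surjective, and its kernel is a direct summand of rank $p-1$. The image of $D$ is generated by the elements $z^jDz$ with $0\leq j\leq p-2$, which form part of a basis. So it is also a direct summand of rank $p-1$. Being contained in the kernel of $N$, it equals this kernel. Finally, a bounded exact sequence of locally free sheaves stays exact under base change.
\end{proof}

The grading gives an action of $\GG_m$ on all of the above schemes. The next two facts on $V_0$ will control the singularities of our threefolds.

\begin{proposition}
\label{volume form}
The threefold $V_0$ carries a $3$-form without zeros that is homogeneous of degree zero.
\end{proposition}

\begin{proof}
The residue $\Omega=dx_1\wedge\ldots\wedge dx_4/dF$ is a $3$-form on $U_0$ without zeros. It has degree $2p-(p+1)=p-1$ by (A1), and its Lie derivative along $D$ vanishes by (A2).

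On $U_0$ we have $D^p=0$ and $N(1)=0$. By Proposition \ref{exact sequence}, there is locally a function $s$ with $Ds=1$. Then $U_0$ is locally obtained from $V_0$ by adjoining the $p$-th root $s$ of the function $y=s^p$. Since $U_0$ is smooth, the form $dy$ has no zeros on $V_0$. Extend $y$ to local \'etale coordinates $y,z_1,z_2$ on $V_0$. Then $s,z_1,z_2$ are \'etale coordinates on $U_0$, in which $D=\partial/\partial s$. Write
$$
\Omega=g\,ds\wedge dz_1\wedge dz_2.
$$
The vanishing of the Lie derivative means $Dg=0$, so $g$ is a unit on $V_0$. We set
$$
\Omega'=g\,dy\wedge dz_1\wedge dz_2.
$$

Let us check that this does not depend on the choices. Suppose $s',z_1',z_2'$ is another choice, and $y'=s'^p$. Then $s'=s+h$ for some function $h$ on $V_0$, hence $y'=y+h^p$ and $dy'=dy$. With $J=\det(\partial z_i'/\partial z_j)$ we get
$$
dy'\wedge dz_1'\wedge dz_2'=J\,dy\wedge dz_1\wedge dz_2.
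$$
The pullback of $dy$ to $U_0$ vanishes. So on $U_0$ we have $dz_1'\wedge dz_2'=J\,dz_1\wedge dz_2$, and $dh$ is a linear combination of $dz_1$ and $dz_2$. This gives
$$
ds'\wedge dz_1'\wedge dz_2'=J\,ds\wedge dz_1\wedge dz_2.
$$
Consequently the local forms glue to a form $\Omega'$ on $V_0$ without zeros, which depends only on the pair $(D,\Omega)$.

If we replace $(D,\Omega)$ by $(\alpha D,\beta\Omega)$ with $\alpha,\beta\in k^\times$, then $s,y,g$ get replaced by $\alpha^{-1}s$, $\alpha^{-p}y$, $\alpha\beta g$, and $\Omega'$ gets multiplied by $\alpha^{1-p}\beta$. The action of $\gamma\in\GG_m(k)$ transforms $(D,\Omega)$ into $(\gamma D,\gamma^{p-1}\Omega)$. It therefore fixes $\Omega'$.
\end{proof}

Write $E=t\,\partial/\partial t+\sum w_ix_i\,\partial/\partial x_i$ for the Euler derivation, which multiplies each homogeneous element by its degree.

\begin{lemma}
\label{coprime degrees}
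The degrees of the homogeneous elements of $A$ that do not vanish identically on $V_0$ generate the group $\ZZ$.
\end{lemma}

\begin{proof}
Let $Q$ be the ring obtained from $R/tR$ by inverting all non-zero homogeneous elements. It suffices to invert their $p$-th powers. So by Proposition \ref{exact sequence}, the kernel $Q'$ of $D$ on $Q$ is a localization of $A/tA$. The group in question consists of the degrees of the non-zero homogeneous elements of $Q'$.

By the same proposition there is some $s\in Q$ with $Ds=1$. We may take it homogeneous of degree $-1$. Then $Q=Q'[s]$ and $s^p\in Q'$, so our group contains $p$. Suppose that it equals $p\ZZ$. Then $E$ vanishes on $Q'$, and $E(s)=-s$, whence $E=-sD$. Since $D$ has no zeros on $U_0$, the rational function $s$ is regular on $U_0$. By normality it belongs to $R/tR$. This is impossible, because it has negative degree.
\end{proof}

\section{Singularities and canonical class}
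\label{singularities}

We now pass to the normal projective threefolds
$$
Y=\Proj(R)\quad\text{and}\quad X=\Proj(A),
$$
which are related by a finite homeomorphism $\nu\colon Y\to X$. Over the locus $t\neq0$, the morphism $\pi$ is the product of $\nu$ with the identity of $\GG_m$, so $\deg(\nu)=p$. Let $S\subset X$ be the irreducible surface defined by $t=0$.

A closed point $q\in X$ corresponds to a homogeneous prime ideal in $A$. We write $r=r(q)$ for the greatest common divisor of the degrees of the homogeneous elements outside this ideal, and call it the \emph{index} of $q$. Note that $r=1$ for $q\notin S$, because $t$ has degree one.

We say that $q$ has \emph{type $\frac1r(b_0,b_1,b_2)$} if the complete local ring $\widehat{\O}_{X,q}$ is the degree-zero part of $k[[z_0,z_1,z_2]]$, for the $\ZZ/r\ZZ$-grading with $\deg(z_i)=b_i$. In other words, it is the ring of invariants for the group scheme $\mu_r$. Here $r$ may be divisible by $p$.

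\begin{proposition}
\label{local structure}
The points of index one are smooth points of $X$. Each point of index $r>1$ has type $\frac1r(1,b,-b)$, for some integer $b$ prime to $r$.
\end{proposition}

\begin{proof}
Let $A'$ be the graded ring obtained from $A$ by inverting all homogeneous elements that do not vanish at $q$, and $\primid\subset A'$ be the prime ideal of $q$. Then $A'_0=\O_{X,q}$, there is a homogeneous unit $e\in A'$ of degree $r$, and $A'/\primid=k[e^{\pm1}]$. Since $V$ is smooth, the graded module $\primid/\primid^2$ is free of rank three over $k[e^{\pm1}]$. By the graded Nakayama Lemma, any homogeneous basis lifts to homogeneous generators $z_0,z_1,z_2$ of $\primid$.

The ring $T=A'/(e-1)$ is graded by $\ZZ/r\ZZ$, and each $A'_m$ maps bijectively to the component given by the class of $m$. In particular $T$ is finite over its degree-zero part $\O_{X,q}$. It is local with maximal ideal $\primid T$, because $T/\primid T=k$ and the $z_i^r$ belong to the maximal ideal of $\O_{X,q}$. So $T$ is a three-dimensional regular local ring, with completion $k[[z_0,z_1,z_2]]$. Thus $q$ has type $\frac1r(b_0,b_1,b_2)$ with $b_i=\deg(z_i)$. This settles the case $r=1$.

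Suppose $r>1$. Then $t\in\primid$, and $t\notin\primid^2$ because $V_0$ is smooth. So we may take $z_0=t$, and have $b_0=1$. The restriction of $\omega_{V_0}$ to the smooth curve $\Spec k[e^{\pm1}]$ is generated by the form $e^{-1}de\wedge dz_1\wedge dz_2$, which has degree $b_1+b_2$. By Proposition \ref{volume form} it also has a generator of degree zero. The two generators differ by a unit of $k[e^{\pm1}]$, hence $b_1+b_2\equiv0$ modulo $r$.

Finally, assume that some prime $l$ divides both $b_1$ and $r$. Then all degrees that occur in $T/tT\subset k[[z_1,z_2]]$ are multiples of $l$, and the same holds for $A'/tA'$. Thus each homogeneous element of $A$ whose degree is prime to $l$ vanishes on $V_0$. This contradicts Lemma \ref{coprime degrees}.
\end{proof}

By a \emph{terminal Fano threefold} we mean a normal projective threefold with terminal singularities whose anticanonical divisor is ample.

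\begin{theorem}
\label{terminal fano}
The scheme $X$ is a $\QQ$-factorial terminal Fano threefold of Picard number one. We have
$$
-K_X\sim_\QQ S\quad\text{and}\quad(-K_X)^3=\frac{p+1}{p\,w_1w_2w_3w_4}.
$$
\end{theorem}

\begin{proof}
A point of type $\frac1r(1,b,-b)$ with $r>1$ and $b$ prime to $r$ is an isolated singularity, which is \'etale locally toric by Artin approximation. Its discrepancies can be computed on a toric resolution, and do not depend on the characteristic. For $0<j<r$, the fractional parts of $j/r$, $jb/r$ and $-jb/r$ add up to $1+j/r>1$. So the singularity is terminal, by the toric criterion in \cite[\S4]{Rei}. Thus $X$ is terminal, and its smooth locus $X^\circ$ is the set of points of index one.

A local complete intersection ring that is regular in codimension $\leq3$ is factorial (\cite[expos\'e XI, corollaire 3.14]{SGA2}). This applies to $R$ at its vertex, so the graded ring $R$ is factorial, and $\Cl(Y)\otimes\QQ$ is one-dimensional. The pullback $\Cl(X)\otimes\QQ\to\Cl(Y)\otimes\QQ$ is injective, because $\nu$ is finite and surjective. Hence $\Cl(X)\otimes\QQ$ is generated by the ample $\QQ$-Cartier divisor $S$. In particular, $X$ is $\QQ$-factorial of Picard number one, and $K_X+S\sim_\QQ\varepsilon S$ for some rational number $\varepsilon$.

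Over $X^\circ$, the projection $V\to X$ is a $\GG_m$-torsor. So the surface $S^\circ=S\cap X^\circ$ is smooth, and the invariant form from Proposition \ref{volume form}, contracted with the Euler field, trivializes its canonical sheaf. Since $S\smallsetminus S^\circ$ is finite, there is a complete curve $\Gamma\subset S^\circ$. The Adjunction Formula gives $(K_X+S)\cdot\Gamma=0$, whence $\varepsilon=0$. Finally,
$$
p\,S^3=(\nu^*S)^3=\frac{\deg(F)}{w_1w_2w_3w_4},
$$
which is the formula for the degree.
\end{proof}

\section{Torsion and cohomology}
\label{torsion}

We continue with the threefold $X$ attached to an admissible pair. Write $\O_X(m)$ and $\O_Y(m)$ for the coherent sheaves given by the shifted graded modules $A(m)$ and $R(m)$. For each scalar $c\in k$ with $c^p=\lambda c$, we consider the $\O_X$-module
$$
\shL_c=\Ker\bigl(D-ct\colon\nu_*\O_Y\lra\nu_*\O_Y(1)\bigr).
$$
The main point of the next result is that these sheaves are invertible even at the singularities.

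\begin{proposition}
\label{torsion sheaves}
The sheaves $\shL_c$ are invertible, and $c\mapsto\shL_c$ is an injective homomorphism
$$
\{c\in k\mid c^p=\lambda c\}\lra\Pic(X).
$$
In particular, $\Pic(X)$ contains an element of order $p$ if $\lambda\neq0$.
\end{proposition}

\begin{proof}
Consider the operator $\nabla=D-ct$ on $R$. Since $D$ commutes with multiplication by $t$, we have $\nabla^p=D^p-c^pt^p=a\nabla$.

Let $q\in X$ be a closed point of index $r$, and $u\in U$ be a closed point above it. Choose $z\in R$ with $z(u)=0$ and $(Dz)(u)\neq0$. The element $(\nabla^{p-1}-a)(z^{p-1})$ is killed by $\nabla$. It is congruent to $(p-1)!\,(Dz)^{p-1}$ modulo $z$, so it does not vanish at $u$. As $\nabla$ is homogeneous, its kernel is graded. We thus find a homogeneous $f\in R$ with
$$
Df=ctf\quad\text{and}\quad f(u)\neq0.
$$

We claim that $r$ divides $\deg(f)$. If $q\notin S$ we have $r=1$, and there is nothing to prove. Suppose $q\in S$. The restriction of $f$ to $U_0$ is killed by $D$, so it is a function on $V_0$, by Proposition \ref{exact sequence}. Restricting further to the curve $\Spec k[e^{\pm1}]$ from the proof of Proposition \ref{local structure}, we get a non-zero homogeneous element of $k[e^{\pm1}]$. Its degree is a multiple of $r$, which proves the claim.

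Dividing $f$ by a power of $e$, we obtain a unit $f_0$ of the local ring $(\nu_*\O_Y)_q$ with $Df_0=ctf_0$. For each $g$ in this ring we have $\nabla(gf_0)=D(g)f_0$. Hence the stalk of $\shL_c$ at $q$ equals $\O_{X,q}f_0$, and $\shL_c$ is invertible. This description also shows that multiplication gives isomorphisms $\shL_c\otimes\shL_{c'}\to\shL_{c+c'}$.

The global sections of $\shL_c$ lie in $H^0(Y,\O_Y)=k$, and $\nabla(1)=-ct$. So for $c\neq0$ the sheaf $\shL_c$ has no non-zero global section, and is not trivial.
\end{proof}

For $\lambda=0$ the torsion becomes infinitesimal, and is detected by cohomology:

\begin{proposition}
\label{cohomology}
There are identifications
$$
H^1(X,\O_X)=\Ker(N\colon R_1\to A_p),\qquad H^2(X,\O_X)=\Coker(N\colon R_1\to A_p),
$$
and we have $H^3(X,\O_X)=0$ and $\chi(\O_X)\geq1$.
\end{proposition}

\begin{proof}
Taking homogeneous components in Proposition \ref{exact sequence}, we get exact sequences
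$$
0\lra\O_X(m)\lra\nu_*\O_Y(m)\stackrel{D}{\lra}\nu_*\O_Y(m+1)\stackrel{N}{\lra}\O_X(m+p)\lra0.
$$
Splicing them for $m=0,p,2p,\ldots$ gives a resolution of $\O_X$ by sheaves $\nu_*\O_Y(m)$ with $m\geq0$. The ring $R$ is Gorenstein of dimension four, and (A1) shows that its graded canonical module is $R(-p)$. So for $m\geq0$ we have $H^0(Y,\O_Y(m))=R_m$, and the higher cohomology groups of $\O_Y(m)$ vanish. Consequently, the cohomology of $\O_X$ is computed by the complex
$$
R_0\stackrel{D}{\lra}R_1\stackrel{N}{\lra}R_p\stackrel{D}{\lra}R_{p+1}\lra\ldots
$$
The first map is zero and the third has kernel $A_p$, which gives the two identifications.

The group $H^3(X,\O_X)$ is dual to $H^0(X,\omega_X)$, which vanishes because $-K_X$ is ample. Thus $\chi(\O_X)=1-\dim R_1+\dim A_p$. The $p$-th powers of a basis of $R_1$ are linearly independent elements of $A_p$, so $\chi(\O_X)\geq1$.
\end{proof}

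\begin{corollary}
\label{non-vanishing}
If $\lambda=0$ then $h^2(\O_X)\geq h^1(\O_X)\geq1$. If $\lambda\neq0$ then $h^2(\shL_c)\geq1$ for each $c\neq0$ with $c^p=\lambda c$.
\end{corollary}

\begin{proof}
We have $N(t)=-\lambda t^p$, so the first assertion follows from the proposition. The sheaf $\shL_c$ is numerically trivial, hence $\chi(\shL_c)=\chi(\O_X)\geq1$ by \cite[Chapter II, \S2]{Kle}. For $c\neq0$ we saw that $h^0(\shL_c)=0$, which forces $h^2(\shL_c)\geq1$.
\end{proof}

\section{Hamiltonian vector fields}
\label{hamiltonian}

It remains to find admissible pairs. The delicate condition is (A3). Both $D^p$ and $aD$ are $k[t]$-linear derivations, so it suffices to check it on the variables. Moreover, if it holds on some element $x$, then it also holds on $Dx$, because $D(a)=0$. We start with the small primes, where two copies of a plane vector field suffice.

\begin{proposition}
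\label{small primes}
For $p\in\{2,3,5\}$ and each $\lambda\in k$ there is an admissible pair with parameter $\lambda$. The respective weights are $(1,1,1,1)$, $(1,2,1,2)$ and $(2,3,2,3)$.
\end{proposition}

\begin{proof}
Consider the following polynomials $h\in k[t,x,y]$ of degree $p+1$, and the vector fields given by $Dx=-\partial h/\partial y$ and $Dy=\partial h/\partial x$:
$$
\begin{array}{ccccc}
\toprule
p&\deg(x),\deg(y)&h&Dx&Dy\\
\midrule
2&1,\,1&xy(x+y+a)&x^2+ax&y^2+ay\\
3&1,\,2&y^2+x^4-ax^2&y&x^3+ax\\
5&2,\,3&2y^2+2x^3+ax&y&x^2+a\\
\bottomrule
\end{array}
$$
These have degree one and divergence zero, and they kill $h$. For $p=2$ we have $D^2x=aDx$, and likewise for $y$. For $p=3$ we have $D^3x=D(x^3+ax)=aDx$. For $p=5$ we compute
$$
D^3x=2xy\quad\text{and}\quad D^4x=2y^2+2x^3+2ax=h+ax,
$$
whence $D^5x=aDx$. So $D^p=aD$ in all three cases.

Now let $D$ act in this way on both pairs $(x_1,x_2)$ and $(x_3,x_4)$, and set $H=h(x_1,x_2)+h(x_3,x_4)$. For each $\delta\in k$, the polynomial $F=H-\delta t^{p+1}$ satisfies (A1)--(A3), and the two ideals in (A4) coincide. The table shows that the origin is the only common zero of the $Dx_i$ with $t=0$, and that there are only finitely many with $t=1$. Thus (A4) holds if $\delta$ differs from the values of $H$ at these points.
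\end{proof}

We now come to the crucial case $p=7$. Here we take the weights $(w_1,\ldots,w_4)=(2,3,4,5)$, and define
\begin{gather*}
Dx_1=x_2,\qquad Dx_2=x_3,\qquad Dx_3=x_4,\qquad Dx_4=3x_1x_3+5x_2^2+4x_1^3+3a,\\
H=2x_2x_4+6x_3^2+4x_1x_2^2+5x_1^4+ax_1.
\end{gather*}

\begin{proposition}
\label{seven}
Suppose $p=7$ and $\lambda^4\neq-1$. Then the above derivation $D$ and the polynomial $F=H-t^8$ form an admissible pair with parameter $\lambda$.
\end{proposition}

\begin{proof}
Condition (A1) is clear. The divergence vanishes, because $Dx_i$ does not involve $x_i$. Computing with integer coefficients, we get
$$
DH=14x_3x_4+x_2\,(14x_1x_3+14x_2^2+28x_1^3+7a),
$$
which gives (A2). Next, we have $D^4x_1=Dx_4$, and modulo seven
\begin{align*}
D^5x_1&=3x_1x_4+6x_2x_3+5x_1^2x_2,\\
D^6x_1&=9x_2x_4+6x_3^2+14x_1^2x_3+25x_1x_2^2+12x_1^4+9ax_1=H+ax_1.
\end{align*}
Thus $D^7x_1=aDx_1$. The other variables are iterated derivatives of $x_1$, so (A3) follows.

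The partial derivatives of $F$ with respect to $x_4,x_3,x_2,x_1$ are
$$
2x_2,\qquad5x_3,\qquad2x_4+x_1x_2,\qquad4x_2^2-x_1^3+a.
$$
Their common zeros are given by $x_2=x_3=x_4=0$ and $x_1^3=a$. The same holds for the $Dx_i$, because $4x_1^3+3a=4(x_1^3-a)$. At such a point we have $F=-x_1^4-t^8$. If this vanishes too, then $\lambda^4t^{24}=x_1^{12}=-t^{24}$. Hence $t=0$, and then $x_1=0$. This proves (A4).
\end{proof}

Note that $D$ is the reduction modulo seven of the differential equation
$$
x''''=10xx''+5(x')^2-10x^3+\text{const}.
$$
This is an integrated form of the stationary Korteweg--de Vries equation of order five, whose flow is linearized on Jacobians of curves of genus two (see \cite{Mum}). We make no use of this interpretation.

\section{Consequences for Mori theory}
\label{consequences}

Combining the preceding sections, we obtain our main result:

\begin{theorem}
\label{main}
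Let $k$ be an algebraically closed field of characteristic $p\in\{2,3,5,7\}$. Then there are $\QQ$-factorial terminal Fano threefolds $X$ and $X'$ of Picard number one with the following properties:
\begin{enumerate}
\item[\rm(i)] There is an invertible sheaf $\shL$ on $X$ of order $p$, and $H^2(X,\shL)\neq0$.
\item[\rm(ii)] The groups $H^1(X',\O_{X'})$ and $H^2(X',\O_{X'})$ are non-zero.
\item[\rm(iii)] All singularities of $X$ and $X'$ are of type $\frac1r(1,b,-b)$ with $b$ prime to $r$.
\item[\rm(iv)] Both threefolds have anticanonical degree $3/2$, $1/3$, $1/30$, $1/105$ for $p=2,3,5,7$, respectively.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $X$ and $X'$ be the threefolds attached to the admissible pairs from Propositions \ref{small primes} and \ref{seven}, with parameters $\lambda=1$ and $\lambda=0$, respectively. Theorem \ref{terminal fano} shows that they are $\QQ$-factorial terminal Fano threefolds of Picard number one, and gives (iv). Assertion (iii) is Proposition \ref{local structure}. With $\shL=\shL_1$, assertions (i) and (ii) follow from Proposition \ref{torsion sheaves} and Corollary \ref{non-vanishing}.
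\end{proof}

\begin{corollary}
For $p\in\{2,3,5,7\}$, each of the following statements fails for some $\QQ$-factorial terminal projective threefold $X$ and some Cartier divisor $L$ on it:
\begin{enumerate}
\item[\rm(i)] If $L$ is nef and $L-K_X$ is ample, then $|mL|$ is base point free for all $m\gg0$.
\item[\rm(ii)] If $f\colon X\to Z$ is the contraction of a $K_X$-negative extremal ray on which $L$ has degree zero, then $\O_X(L)$ is the pullback of an invertible sheaf on $Z$.
\item[\rm(iii)] If $-K_X$ is ample and $L$ is nef, then $H^i(X,\O_X(L))=0$ for all $i>0$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $X$ and $\shL=\O_X(L)$ as in the theorem. Then $L$ is numerically trivial, so it is nef and $L-K_X$ is ample. But $|mL|$ is empty whenever $m$ is prime to $p$, so (i) fails. The structure morphism $X\to\Spec(k)$ is the contraction of the only extremal ray, and $\shL$ is not trivial, so (ii) fails. Statement (iii) fails because $H^2(X,\shL)\neq0$.
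\end{proof}

In characteristic seven, the threefolds are defined over the prime field $\FF_7$, and their singularities can be listed:

\begin{theorem}
\label{basket}
The threefolds attached to the pairs from Proposition \ref{seven} have exactly six singular points, of indices $2,2,3,5,7,7$. In particular,
$$
\sum\Bigl(r-\frac1r\Bigr)=24+\frac{19}{105}.
$$
\end{theorem}

\begin{proof}
Let $u\in U$ be a closed point, and $r$ be the index of its image in $X$. Write $r'$ for the greatest common divisor of the weights of those variables that do not vanish at $u$. This number is prime to seven. Since $A\subset R$ contains all seventh powers, we have $r=r'$ or $r=7r'$.

The second case occurs if and only if the Euler field on $V$ vanishes at $\pi(u)$. By the proof of Proposition \ref{exact sequence}, the kernel of the tangent map of $\pi$ at $u$ is spanned by $D$. So the condition means that the non-zero tangent vectors $D$ and $E$ at $u$ are proportional. As $D$ has degree one, each $\GG_m$-orbit of such points contains exactly one point where $D=E$. The latter is given by the equations
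$$
t=0,\qquad x_2=2x_1,\qquad x_3=3x_2,\qquad x_4=4x_3,\qquad Dx_4=5x_4.
$$
The first four turn the last one into $x_1(4x_1-1)(x_1+1)=0$. So there are two non-zero solutions. They lie on $U$, because $8F=E(F)=D(F)=0$ at these points. Both have $r'=1$, and yield two points of index seven.

It remains to list the points of $Y$ with $r'>1$. The coordinate points for $x_2$ and $x_4$ lie on $Y$, and have $r'=3$ and $r'=5$. Any other such point satisfies $t=x_2=x_4=0$ and $6x_3^2+5x_1^4=0$, which gives two points with $r'=2$. Finally,
$$
2\cdot\frac32+\frac83+\frac{24}5+2\cdot\frac{48}7=\frac{2539}{105}=24+\frac{19}{105},
$$
as asserted.
\end{proof}

Let us also record a local consequence. It shows that in the theorem of \cite{ABL} on the Cohen--Macaulay property, the bound $p>5$ does not carry over to dimension four.

\begin{proposition}
In characteristic seven there is an isolated four-dimensional canonical singularity of depth two.
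\end{proposition}

\begin{proof}
Take the ring $A$ attached to Proposition \ref{seven} with $\lambda=0$, and set $X=\Proj(A)$. The punctured spectrum $V$ is smooth. The local cohomology group at the vertex
$$
H^2_\maxid(A)=\bigoplus_{m\in\ZZ}H^1(X,\O_X(m))
$$
is non-zero by Corollary \ref{non-vanishing}. Since $A$ is normal, the depth is two.

Let $g\colon W\to X$ be the relative spectrum of $\bigoplus_{m\geq0}\O_X(m)$. The canonical morphism $W\to\Spec(A)$ is proper, contracts the zero section $Z$, and is an isomorphism elsewhere. By Proposition \ref{local structure} and its proof, the singularities of $W$ are quotient singularities of type $\frac1r(1,b,-b,-1)$. These are toric and Gorenstein, hence canonical. Over the smooth locus of $X$ the morphism $g$ is a line bundle. It follows that $K_W+Z\sim g^*K_X$, and that the function $t$ has divisor $Z+g^*S$. With Theorem \ref{terminal fano} we get $K_W\sim_\QQ0$. So $\Spec(A)$ is $\QQ$-Gorenstein and $W\to\Spec(A)$ is crepant. Thus $\Spec(A)$ is canonical.
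\end{proof}

We do not know whether seven is the largest prime for which $(*)$ fails in dimension three. By the results of Sections \ref{singularities} and \ref{torsion}, any admissible pair with $\lambda\neq0$ in characteristic $p\geq11$ would give a further counterexample.

\end{document}
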